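\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{On Noncommutative Minimal Self--Joinings}
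\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $W^{*}$--dynamical systems on injective factors with minimal self--joinings of all orders, carrying Rudolph's theorem over to noncommutative joining theory. The hyperfinite $\mathrm{II}_1$ factor has a mixing automorphism and a mixing flow with this property, and the injective $\mathrm{III}_1$ factor has a faithful normal state whose modular flow has it. For this state, no proper nontrivial subalgebra admits a state--preserving conditional expectation, and every state--preserving automorphism is modular. We deduce a weak closure theorem for generic automorphisms and generic states.
\end{abstract}
\maketitle

\section{Introduction}

An action of $\Z$ or $\R$ has some self--joinings for trivial reasons: the product joining, the graphs of the time evolution, and averages of these. Every symmetry and every subsystem gives a self--joining, so a system with no others is extremely rigid. In this paper we prove that such systems exist on the hyperfinite $\mathrm{II}_1$ factor $R$ and on the injective $\mathrm{III}_1$ factor $R_\infty$.

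In the commutative case this is a theorem of D. Rudolph \cite{Ru}. Building on Ornstein's random construction of a mixing transformation with no roots \cite{Or}, he produced a transformation with \textit{minimal self--joinings}. From its Cartesian powers he assembled a long list of counterexamples, among them two systems that have no common subsystem and yet are not disjoint, which answered a question of Furstenberg \cite{Fu}. Much of the later theory grew out of this example, see for instance \cite{JR}, \cite{Ki1} and \cite{Ki2}.

Noncommutative joinings were introduced in various forms by Sauvageot and Thouvenot \cite{ST}, Duvenhage \cite{Du}, and Kerr, Li and Pichot \cite{KLP}. Bannon, Cameron and Mukherjee \cite{BCM} developed the theory for von Neumann algebras of arbitrary type. They identified joinings with equivariant Markov maps and used them to characterize ergodicity, weak mixing and primeness. Rudolph's example has had no counterpart in this theory. We do not know of an earlier automorphism of $R$ that is even \textit{prime}, that is, has no invariant von Neumann subalgebra other than $\C1$ and $R$. The usual ways of passing from commutative to noncommutative dynamics cannot give one. An extension to a crossed product preserves the original abelian algebra, a tensor shift preserves a diagonal, and a Bogoliubov automorphism preserves the even part.

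In type $\mathrm{III}$ the problem arises even without a group action, since the joinings of \cite{BCM} intertwine the modular flows. The self--joinings of a faithful normal state $\varphi$ are the $\varphi$--preserving unital completely positive maps that commute with $\sigma^\varphi$. They include all $\varphi$--preserving automorphisms and conditional expectations. Herman and Takesaki \cite{HT} found a state on $R_\infty$ with ergodic modular flow. Marrakchi and Vaes \cite{MV} proved that such states are generic on every $\mathrm{III}_1$ factor with separable predual, and related results on ergodic cocycle perturbations appear in \cite{MV} and \cite{HM}. Ergodicity only excludes fixed points, and leaves room for many subsystems and symmetries.

Our main result (Theorem \ref{Main}) provides three mixing systems with minimal self--joinings: an automorphism of $R$, a flow on $R$, and the modular flow of a faithful normal state $\varphi$ on $R_\infty$. In the last case, every $\varphi$--preserving unital completely positive map commuting with $\sigma^\varphi$ has the form
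\begin{equation}\label{Intro}
x\mapsto\int_{\R}\sigma^\varphi_t(x)\,d\mu(t)+(1-\mu(\R))\,\varphi(x)1
\end{equation}
for a positive measure $\mu$ of mass at most one. As in \cite{Ru}, the theorem holds in all orders: it lists the joinings between any two tensor products of copies of the system, run at arbitrary nonzero integer speeds.

It follows that the automorphism of $R$ is prime and commutes only with its powers. For the state on $R_\infty$, the modular orbit of any nonscalar operator generates the whole factor, and the only state--preserving automorphisms are the modular ones (Corollary \ref{Prime}). We determine all subsystems of the tensor powers (Theorem \ref{Subsystems}) and obtain Rudolph's counterexamples on factors (Corollary \ref{Machine}). The tracial examples are disjoint from every commutative system (Corollary \ref{Classical}). Finally, the centralizer of a generic automorphism of $R$ is the closure of its powers, and the symmetry group of a generic state on $R_\infty$ is the closure of its modular group (Theorem \ref{Generic}).

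The classical proofs approximate the whole algebra by the levels of a single tower, which is impossible for a noncommutative algebra. We instead couple a finite--dimensional system to a \textit{bath} and to a slow \textit{clock}. At each tick of the clock, the system and the bath are scrambled by a random unitary that conserves energy. If the clocks on the two sides of a joining disagree, the two sides are scrambled independently and lose all correlation. If the clocks agree, both sides are scrambled by the same unitary, and Schur's lemma shows that only a time shift survives.

Several ingredients are borrowed. The random unitaries play the part of Ornstein's random spacers, and the inductive scheme resembles approximation by conjugation \cite{AK}. Approximating a joining by averages of off--diagonals and then invoking mixing is the pattern known from rank one systems (cf. \cite{Ki2}). Averaging over a unitary group is the twirl of quantum information theory \cite{We}, and baths with exponential degeneracies are standard in quantum thermodynamics \cite{HO}.

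Background and the definition of minimal self--joinings are in \S2. In \S3 we prove two finite--dimensional averaging lemmas, and in \S4 we use them to build the systems. The main theorem is proved in \S5, and \S6 contains the applications.

\section{Preliminaries}

Von Neumann algebras have separable preduals and act in standard form, with modular conjugation $J$. For a faithful normal state $\varphi$ we write $\Omega_\varphi$ for its vector in the positive cone, and $\norm{x}_\varphi=\norm{x\Omega_\varphi}$. Throughout, $G$ is $\Z$ or $\R$, and $G\cup\{\infty\}$ is its one--point compactification.

\subsection{Modular Theory}\label{Facts}
We use three known facts.
\begin{enumerate}
\item If faithful normal states $\varphi_k$ converge in norm to a faithful normal state $\varphi$, then $\Omega_{\varphi_k}\to\Omega_\varphi$, and $\Delta_{\varphi_k}^{it}\to\Delta_\varphi^{it}$ strongly for every $t$ \cite[Chapter IX]{Ta}.
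\item If $M\neq\C$ has a faithful normal state with trivial centralizer, then $M$ is a factor of type $\mathrm{III}_1$ \cite{Lo}. If $M$ is also injective, then $M\cong R_\infty$ \cite{Ha}.
\item On a factor of type $\mathrm{III}_1$, the unitary orbit of a faithful normal state is norm dense in the normal states \cite{CS}.
\end{enumerate}

\subsection{Joinings}
A system $\fM=(M,\varphi,\alpha,G)$ consists of a von Neumann algebra, a faithful normal state, and a continuous state--preserving action. A \textbf{joining} of $\fN$ and $\fM$ is a state $\omega$ on $N\odot M^{op}$ that has the given states as marginals and is invariant under the diagonal actions of $G$ and of the modular groups. By \cite[Theorem 4.6]{BCM}, the formula
\[
\omega(x\otimes y^{op})=\langle\Phi(x)Jy^*J\Omega_\varphi,\Omega_\varphi\rangle
\]
identifies joinings with \textbf{equivariant Markov maps}. These are the unital completely positive maps $\Phi:N\to M$ that preserve the states and intertwine both the actions and the modular groups. Such a map is normal, is a contraction for the GNS norms, and has an adjoint $\Phi^*$ of the same kind \cite[Theorem 4.7]{BCM}. Note that $\abs{\omega(x\otimes y^{op})}\le\norm{x}\norm{y}$.

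Two systems are \textbf{disjoint} if the product state is their only joining. A \textbf{subsystem} is a von Neumann subalgebra invariant under the action and the modular group. The state--preserving conditional expectation onto a subsystem is a self--joining. An \textbf{embedding} is a joining $\Phi$ that is a $*$--homomorphism.

\subsection{Off--Diagonal Joinings}
For $t\in G$ put
\[
\omega_t(x\otimes y^{op})=\langle\alpha_t(x)Jy^*J\Omega_\varphi,\Omega_\varphi\rangle,\qquad
\omega_\infty(x\otimes y^{op})=\varphi(x)\varphi(y).
\]
The system $\fM$ is \textbf{mixing} if $\omega_t\to\omega_\infty$ pointwise as $\abs{t}\to\infty$.

For nonzero integers $l_1,\dots,l_a$, let $\fM^{l_1,\dots,l_a}$ be the system on $(M^{\otimes a},\varphi^{\otimes a})$ with action $t\mapsto\alpha_{l_1t}\otimes\cdots\otimes\alpha_{l_at}$. Fix $a,b\geq1$ and nonzero integers $l_1,\dots,l_{a+b}$, which we call \textit{speeds}. The indices $1,\dots,a$ are \textit{left} and the remaining ones are \textit{right}.

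Let $\cS$ be the set of matrices $s=(s_{ij})$, with $i$ left and $j$ right, and with entries in $G\cup\{\infty\}$, subject to two conditions. Each row and each column has at most one finite entry, and $s_{ij}=\infty$ unless $l_i=l_j$. Then $\cS$ is compact. We say that $i$ and $j$ are \textit{matched} when $s_{ij}$ is finite. For
\begin{equation}\label{Elementary}
z=x_1\otimes\cdots\otimes x_a\otimes(x_{a+1}\otimes\cdots\otimes x_{a+b})^{op}
\end{equation}
we set
\begin{equation}\label{OffDiagonal}
\omega_s(z)=\prod_{i,j\text{ matched}}\omega_{s_{ij}}(x_i\otimes x_j^{op})\prod_{i\text{ unmatched}}\varphi(x_i).
\end{equation}
This is a joining of $\fM^{l_1,\dots,l_a}$ and $\fM^{l_{a+1},\dots,l_{a+b}}$. Its Markov map $\Phi_s$ moves the $i$th tensor factor to the place $j$ matched with $i$ and applies $\alpha_{s_{ij}}$ to it. It applies $\varphi$ to the unmatched left factors and puts $1$ in the unmatched right places. If $\fM$ is mixing, then $s\mapsto\omega_s(z)$ is continuous on $\cS$.

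\begin{definition}\label{MSJ}
A mixing system $\fM$ has \textbf{minimal self--joinings} if, for all $a$, $b$ and all speeds, every joining of $\fM^{l_1,\dots,l_a}$ and $\fM^{l_{a+1},\dots,l_{a+b}}$ equals $\int_{\cS}\omega_s\,d\mu(s)$ for some probability measure $\mu$ on $\cS$.
\end{definition}

For a modular flow with $a=b=1$ and both speeds equal to $1$, this is Eq. \eqref{Intro}.

\subsection{Finite Systems}
From now on we fix one of the three cases
\[
(G,\beta)=(\Z,0),\quad(\R,0),\quad(\R,1).
\]
A \textbf{finite system} $(\cH,U,T)$ consists of a finite--dimensional Hilbert space $\cH$, a unitary representation $U$ of $G$ on $\cH$, and a positive integer $T$ with $U_T=1$. Put $\gamma=2\pi/T$. Let $\Lambda$ be the dual of $G/T\Z$, so that $\Lambda=\Z$ if $G=\R$ and $\Lambda=\Z/T\Z$ if $G=\Z$. Then
\[
U_t=\sum_{\lambda\in\Lambda}e^{i\gamma\lambda t}e_\lambda
\]
with orthogonal projections $e_\lambda$. We give $\B(\cH)$ the action $\Ad U_t$ and the state $\varphi=\Tr(\rho\,\cdot)$, where
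\[
\rho=Z^{-1}\sum_\lambda e^{\beta\gamma\lambda}e_\lambda,\qquad Z=\sum_\lambda e^{\beta\gamma\lambda}\Tr(e_\lambda).
\]
For $\beta=0$ the exponentials are read as $1$, and $\varphi$ is the trace. For $\beta=1$ the action is the modular group of $\varphi$.

The algebra $\B(\cH)\otimes\B(\cH)^{op}$ acts on the Hilbert--Schmidt operators by $(x\otimes y^{op})\xi=x\xi y$, and $\Omega_\varphi=\rho^{1/2}$. Hence
\begin{equation}\label{Fourier}
\omega_t(x\otimes y^{op})=Z^{-1}\sum_{\lambda,\lambda'}e^{i\gamma(\lambda-\lambda')t}\,e^{\beta\gamma(\lambda+\lambda')/2}\Tr(e_\lambda xe_{\lambda'}y).
\end{equation}

\section{Two Averaging Lemmas}

\subsection{The Bath}
Let $(\cH,U,T)$ be a finite system, and let $m$ and $N$ be positive integers. Put $I=\{1,\dots,N\}$ if $G=\R$, and $I=\Lambda$ if $G=\Z$. The \textbf{bath} is the finite system on
\[
\cB=\bigoplus_{j\in I}\cB_j,\qquad\dim\cB_j=\lceil me^{-\beta\gamma j}\rceil,
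\]
in which $t\in G$ acts on $\cB_j$ as the scalar $e^{i\gamma jt}$.

Let $(\cK,U^\cK,T)$ be the tensor product of the system and the bath, and regard $\B(\cH)$ as a subalgebra of $\B(\cK)$. The density $\rho_\cK$ is the tensor product of the two densities. Denote the spectral projections of $U^\cK$ by $P_E$, for $E\in\Lambda$, their ranges by $\cK_E$, and their ranks by $d_E$. Let $\cU$ be the group of unitaries of $\cK$ that commute with every $P_E$. These unitaries commute with $U^\cK$ and $\rho_\cK$. Using the Haar measure of $\cU$, define
\begin{align*}
\cT_1(x)&=\int_\cU WxW^*\,dW,\\
\cT_2(x\otimes y^{op})&=\int_\cU WxW^*\otimes(WyW^*)^{op}\,dW.
\end{align*}

Call $E$ \textit{interior} if $E-\lambda\in I$ whenever $e_\lambda\neq0$. Let $Q$ be the sum of the $P_E$ over the interior $E$, and put $\widehat Q=Q\otimes Q^{op}$. Finally, let $X$ be the disjoint union of $G/T\Z$ and an isolated point $\infty$. For $x,y\in\B(\cH)$ define $f_{x,y}\in C(X)$ by $f_{x,y}(t)=\omega_t(x\otimes y^{op})$.

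The first lemma says that $\cT_2$ retains nothing about the pair $x,y$ except this function.

\begin{lemma}\label{Bath}
Let $\varepsilon>0$. There are $N$, $m$, and a completely positive map $\Psi:C(X)\to\B(\cK)\otimes\B(\cK)^{op}$ with $\Psi(1)=\widehat Q$, such that $\Tr(\rho_\cK Q)\ge1-\varepsilon$ and
\[
\norm{Q\cT_1(x)Q-\varphi(x)Q}\le\varepsilon,\qquad
\bigl\Vert\widehat Q\,\cT_2(x\otimes y^{op})\,\widehat Q-\Psi(f_{x,y})\bigr\Vert\le\varepsilon
\]
for all contractions $x,y\in\B(\cH)$.
\end{lemma}

\begin{proof}
If $G=\Z$, then $Q=1$. If $G=\R$, choose $L$ such that $\abs{\lambda}\le L$ whenever $e_\lambda\ne0$. Then $\lambda+j$ is interior for all such $\lambda$ and all $j$ with $2L<j\le N-2L$. As $m\to\infty$, the distribution of $j$ in the state of the bath becomes uniform on $I$. So we may fix $N$ with $\Tr(\rho_\cK Q)\geq1-\varepsilon$ for all large $m$.

We now let $m\to\infty$. The set of interior $E$ is finite and does not depend on $m$, and neither does $\B(\cH)$. It therefore suffices to check the limits below for fixed $x$, $y$ and fixed interior $E$, $E'$. Since $P_E=\sum_\lambda e_\lambda\otimes1_{\cB_{E-\lambda}}$, we have
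\begin{equation}\label{OneCopy}
\frac{d_E}{m}\to Ze^{-\beta\gamma E},\qquad
\frac{\Tr(P_Ex)}{d_E}=\sum_\lambda\Tr(e_\lambda x)\frac{\dim\cB_{E-\lambda}}{d_E}\to\varphi(x).
\end{equation}
As $\cT_1(x)=\sum_Ed_E^{-1}\Tr(P_Ex)P_E$, this gives the first estimate.

The map $\cT_2$ averages over the representation $\xi\mapsto W\xi W^*$ of $\cU$ on the Hilbert--Schmidt operators on $\cK$. The range of $\widehat Q$ is invariant under this representation. With $E,E'$ running over interior values, it decomposes as
\[
\mathcal F\ \oplus\ \bigoplus_{E\ne E'}\operatorname{Hom}(\cK_{E'},\cK_E)\ \oplus\ \bigoplus_E\operatorname{End}_0(\cK_E).
\]
Here $\mathcal F$ has the orthonormal basis of fixed vectors $\xi_E=d_E^{-1/2}P_E$, and $\operatorname{End}_0$ denotes the operators of trace zero. For large $m$ we have $d_E\geq2$, and the summands other than $\mathcal F$ are irreducible, nontrivial and pairwise inequivalent.

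Put $z=x\otimes y^{op}$. By Schur's lemma, $\widehat Q\cT_2(z)\widehat Q$ preserves each summand. On $\mathcal F$ it is the compression of $z$. On each other summand it is a scalar, namely the normalized trace of the compression of $z$. These scalars are
\[
\frac{\Tr(P_Ex)\Tr(P_{E'}y)}{d_Ed_{E'}}\quad\text{and}\quad
\frac{\Tr(P_Ex)\Tr(P_Ey)-\langle z\xi_E,\xi_E\rangle}{d_E^2-1},
\]
and by Eq. \eqref{OneCopy} both tend to $\varphi(x)\varphi(y)=f_{x,y}(\infty)$. On $\mathcal F$ we have
\begin{align*}
\langle z\xi_{E'},\xi_E\rangle
&=\sum_{\lambda-\lambda'=E-E'}\Tr(e_\lambda xe_{\lambda'}y)\,\frac{\dim\cB_{E-\lambda}}{(d_Ed_{E'})^{1/2}}\\
&\to Z^{-1}\sum_{\lambda-\lambda'=E-E'}e^{\beta\gamma(\lambda+\lambda')/2}\Tr(e_\lambda xe_{\lambda'}y).
\end{align*}
By Eq. \eqref{Fourier}, this limit is the Fourier coefficient of $f_{x,y}$ at $E-E'$.

Accordingly, for $f\in C(X)$ define $\Psi(f)$ on $\mathcal F$ by the Toeplitz matrix
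\[
\langle\Psi(f)\xi_{E'},\xi_E\rangle=\int_{G/T\Z}f(t)e^{-i\gamma(E-E')t}\,dt,
\]
where $dt$ is normalized Haar measure. Let $\Psi(f)$ be the scalar $f(\infty)$ on the rest of the range of $\widehat Q$, and zero on the kernel of $\widehat Q$. Then $\Psi(1)=\widehat Q$. The map $\Psi$ is positive, hence completely positive, and the second estimate holds for large $m$.
\end{proof}

\subsection{The Clock}
Keep $\cK$ and $\cU$ fixed, and consider the algebra $\B(\cK)^{\otimes a}\otimes(\B(\cK)^{op})^{\otimes b}$. A unitary $W$ acts on a right factor by $y^{op}\mapsto(WyW^*)^{op}$. For a partition $\pi$ of $\{1,\dots,a+b\}$, let $\cT_\pi$ be the following average. Choose one Haar unitary in $\cU$ for each block of $\pi$, independently, conjugate all the factors in that block by it, and take the expectation.

Suppose that $(W_c)_{c\in\Z/r\Z}$ is a family in $\cU$. For $\mathbf c=(c_1,\dots,c_{a+b})$, let $A_{\mathbf c}$ be the automorphism that conjugates the $i$th factor by $W_{c_i}$. For speeds $\mathbf l=(l_1,\dots,l_{a+b})$, let $\pi(\mathbf c,\mathbf l)$ be the partition in which $i$ and $j$ share a block exactly when $c_i=c_j$ and $l_i=l_j$.

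\begin{lemma}\label{Clock}
Let $n\geq 1$ and $\varepsilon>0$. For all large $r$ there is a family $(W_c)_{c\in\Z/r\Z}$ in $\cU$ such that, with $K=\lfloor\sqrt r\rfloor$,
\[
\Bigl\Vert\frac1K\sum_{k=1}^KA_{\mathbf c-k\mathbf l}^{-1}(z)-\cT_{\pi(\mathbf c,\mathbf l)}(z)\Bigr\Vert\le\varepsilon\norm{z}
\]
for all $\mathbf c$ and $z$, whenever $a+b\le n$ and $0<\abs{l_i}\le n$ for all $i$.
\end{lemma}

\begin{proof}
Take $r>2nK$, and choose the $W_c$ independently with Haar distribution. Fix $a,b,\mathbf c,\mathbf l$ and a contraction $z$.

Let $i$ and $j$ lie in different blocks. The congruence $c_i-kl_i\equiv c_j-kl_j$ has no solution if $l_i=l_j$, and otherwise has at most one solution with $1\le k\le K$. So all but at most $n^2$ terms of the sum have expectation $\cT_{\pi(\mathbf c,\mathbf l)}(z)$. The expectation of the average is therefore within $2n^2/K$ of this operator.

The average involves at most $nK$ of the $W_c$, and each occurs in at most $n$ terms. Changing one of them moves the average by at most $2n/K$. Apply to the average any real linear functional of norm one. By the bounded differences inequality \cite{McD}, the result deviates from its mean by more than $\delta$ with probability at most $2\exp(-\delta^2K/2n^3)$.

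The algebras involved are finite--dimensional and do not depend on $r$. So it is enough to test finitely many $z$ and finitely many functionals, with a fixed small $\delta$. There are $O(r^n)$ choices of $\mathbf c$ and $\mathbf l$, and a union bound completes the proof.
\end{proof}

\section{The Construction}

\subsection{The Inductive Step}
Start with any finite system $(\cH_0,U^0,T_0)$, for example $\cH_0=\C$ and $T_0=1$. Suppose that $(\cH_n,U^n,T_n)$ has been defined. Write $M_n=\B(\cH_n)$, and let $\gamma_n$, $\rho_n$, $\varphi_n$ and $\omega^n_t$ be the associated objects from \S2.

Choose a bath $\cB$ by Lemma \ref{Bath} with $\varepsilon=2^{-n}$, and let $\cK=\cH_n\otimes\cB$. Then choose $r=r_n\ge2^{n+1}$ and unitaries $W_c$ by Lemma \ref{Clock}, with $n+2$ in place of $n$ and $\varepsilon=2^{-n}$. We omit the index $n$ from $\cB$, $\cK$, $Q$, $\Psi$, $K$ and $W_c$.

The \textbf{clock} is $\ell^2(\Z/r\Z)$, with basis $(\delta_c)$ and corresponding rank one projections $q_c$. Let $D$ be the self--adjoint operator on the clock with eigenvalues $\gamma_nk/r$, for $0\le k<r$, such that $e^{iT_nD}$ is the shift $\delta_c\mapsto\delta_{c+1}$. It commutes with that shift. On $\cH_{n+1}=\cK\otimes\ell^2(\Z/r\Z)$ put
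\[
V=\sum_cW_c\otimes q_c,\qquad h_n=V(1\otimes D)V^*.
\]
Then $0\le h_n\le\gamma_n$, and $V$ and $h_n$ commute with $U^\cK_t\otimes1$ and $\rho_\cK\otimes1$. The next finite system is given by $T_{n+1}=r_nT_n$ and
\begin{equation}\label{Step}
U^{n+1}_t=e^{ith_n}(U^\cK_t\otimes1)=V(U^\cK_t\otimes e^{itD})V^*.
\end{equation}
Its density $\rho_{n+1}$ is proportional to $e^{\beta h_n}(\rho_\cK\otimes1)$. Note that $\gamma_{n+1}\le\gamma_n/2$, so $\gamma_n\le2\pi\,2^{-n}$.

Since $U^\cK_{T_n}=1$, for $x\in M_n$ and $k\in\Z$ we have
\begin{equation}\label{Ticks}
\Ad U^{n+1}_{kT_n}(x)=\sum_cW_cW_{c-k}^*\,x\,W_{c-k}W_c^*\otimes q_c.
\end{equation}

\subsection{The Limit}
We have $M_{n+1}=M_n\otimes F_n$, where $F_n$ is the algebra of the bath and the clock. Give $F_n$ the state $\psi_n$ that is the product of the state of the bath and the trace of the clock. Let $G$ act on $F_n$ by the given action on the bath and trivially on the clock. Define
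\[
M=(M_0,\varphi_0)\otimes\bigotimes_{n\ge0}(F_n,\psi_n).
\]
This is an infinite--dimensional injective factor in which $\bigcup_nM_n$ is weakly dense.

Let $\widetilde\varphi_n=\varphi_n\otimes\psi_n\otimes\psi_{n+1}\otimes\cdots$. Let $\alpha^n$ be the tensor product of $\Ad U^n$ with the actions on $F_n,F_{n+1},\dots$. Then $\alpha^n$ preserves $\widetilde\varphi_n$, and is its modular group if $\beta=1$. By Eq. \eqref{Step},
\[
e^{-\gamma_n}\widetilde\varphi_n\le\widetilde\varphi_{n+1}\le e^{\gamma_n}\widetilde\varphi_n,\qquad
\alpha^{n+1}_t=\Ad(e^{ith_n})\circ\alpha^n_t.
\]
So $\widetilde\varphi_n$ converges in norm to a faithful normal state $\varphi$, and $\alpha^n$ converges to a continuous $\varphi$--preserving action $\alpha$. Moreover,
\begin{equation}\label{Convergence}
\norm{\varphi-\widetilde\varphi_n}\le e^{2\gamma_n}-1=O(2^{-n}),\qquad
\norm{\alpha_t-\alpha^n_t}\le4\gamma_n\abs{t}.
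\end{equation}
If $\beta=0$, then $M=R$ and $\varphi$ is its trace. If $\beta=1$, then $\alpha=\sigma^\varphi$ by \S\ref{Facts}(1).

From now on $\fM=(M,\varphi,\alpha,G)$, and $\omega_t$ refers to this system. Let $x,y\in M_p$ and $n\ge p$. The number $\omega^n_t(x\otimes y^{op})$ can be computed in $M$, using $\widetilde\varphi_n$ and $\alpha^n$. Hence Eq. \eqref{Convergence} and \S\ref{Facts}(1) give
\begin{equation}\label{Local}
\omega^n_t(x\otimes y^{op})\to\omega_t(x\otimes y^{op}),
\end{equation}
uniformly for $t$ in bounded sets, and also for $t=\infty$.

\section{Mixing and Minimal Self--Joinings}

\subsection{Mixing}
We need the convergence in Eq. \eqref{Local} to be uniform over a whole period of the $n$th finite system.

\begin{proposition}\label{Mixing}
The system $\fM$ is mixing. For all $x,y\in\bigcup_pM_p$,
\[
\lim_{n\to\infty}\ \sup_{\abs{t}\le T_n/2}\ \abs{\omega^n_t(x\otimes y^{op})-\omega_t(x\otimes y^{op})}=0.
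\]
\end{proposition}

\begin{proof}
Let $x,y\in M_p$ be contractions. For $n\geq p$ put
\[
g_n(t)=\omega^n_t(x\otimes y^{op})-\varphi(x)\varphi(y).
\]
All implied constants in this proof are absolute. We first compare $g_{n+1}$ with $g_n$.

The vector $\rho_{n+1}^{1/2}$ is within $O(2^{-n})$ of $\rho_\cK^{1/2}\otimes r^{-1/2}1$ in the Hilbert--Schmidt norm, and the latter commutes with $V$. Write $x_t=\Ad U^n_t(x)$ and $w_j(t)=\abs{\langle e^{itD}\delta_0,\delta_j\rangle}^2$, so that $\sum_jw_j(t)=1$. By Eq. \eqref{Step}, up to an error $O(2^{-n})$ the number $\omega^{n+1}_t(x\otimes y^{op})$ equals
\[
\sum_{j\in\Z/r\Z}w_j(t)\cdot\frac1r\sum_{c\in\Z/r\Z}\Tr\bigl(\rho_\cK^{1/2}\,W_c^*x_tW_c\,\rho_\cK^{1/2}\,W_{c+j}^*yW_{c+j}\bigr).
\]
For $j=0$, each trace equals $\omega^n_t(x\otimes y^{op})$, because $W_c$ commutes with $\rho_\cK$.

For $j\ne0$, the mean over $c$ is a mean of the averages in Lemma \ref{Clock}, with $a=b=1$, both speeds equal to $1$, and $\mathbf c=(c,c+j)$. It is thus within $2^{-n}$ of
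\[
\Tr\bigl(\rho_\cK^{1/2}\cT_1(x_t)\rho_\cK^{1/2}\cT_1(y)\bigr)=\Tr\bigl(\rho_\cK\cT_1(x_t)\cT_1(y)\bigr).
\]
The operators $\cT_1(x_t)$ and $\cT_1(y)$ commute with $Q$. So by Lemma \ref{Bath} and Eq. \eqref{Convergence}, this number is $\varphi(x)\varphi(y)+O(2^{-n})$. We conclude that, for all $t\in G$,
\[
g_{n+1}(t)=w_0(t)g_n(t)+O(2^{-n}).
\]
Here
\[
w_0(t)=\Bigl|\frac1{r_n}\sum_{k=0}^{r_n-1}e^{2\pi ikt/T_{n+1}}\Bigr|^2
=\Bigl(\frac{T_n\sin(\pi t/T_n)}{T_{n+1}\sin(\pi t/T_{n+1})}\Bigr)^2,
\]
where the last expression is extended by continuity.

These factors lie in $[0,1]$, and their product over consecutive stages telescopes. For $\abs{t}\le T_n/2$ we have $T_n\abs{\sin(\pi t/T_n)}\ge2\abs{t}$. Since $\abs{g_p}\le2$, it follows that
\begin{equation}\label{Decay}
\abs{g_n(t)}\le\frac{T_p^2}{2t^2}+O(2^{-p})\qquad(n\ge p,\ 0<\abs{t}\le T_n/2).
\end{equation}
Letting $n\to\infty$ gives the same bound for $\abs{\omega_t(x\otimes y^{op})-\varphi(x)\varphi(y)}$, for all $t\neq0$. As $p$ may be taken arbitrarily large, $\fM$ is mixing. The second assertion follows from Eq. \eqref{Local} for bounded $t$, and from Eq. \eqref{Decay} and mixing for large $\abs{t}$.
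\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{Main}
Each of the following can be chosen to be mixing and to have minimal self--joinings:
\begin{enumerate}
\item an automorphism of the hyperfinite $\mathrm{II}_1$ factor;
\item a flow on the hyperfinite $\mathrm{II}_1$ factor;
\item the modular flow of a faithful normal state on the injective $\mathrm{III}_1$ factor.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that the system $\fM$ of \S4 works in each of the three cases. It is mixing by Proposition \ref{Mixing}. If $\beta=1$, mixing makes the centralizer of $\varphi$ trivial, so $M\cong R_\infty$ by \S\ref{Facts}(2).

Fix $a$, $b$, speeds $\mathbf l$, and a joining $\omega$ as in Definition \ref{MSJ}. Let $z$ be as in Eq. \eqref{Elementary}, where the $x_i$ are contractions in some $M_p$. We work at a large stage $n$, and $o(1)$ refers to $n\to\infty$. Note that $\omega$ restricts to a state on the matrix algebra $M_{n+1}^{\otimes a}\otimes(M_{n+1}^{op})^{\otimes b}$. For $\mathbf c\in(\Z/r_n\Z)^{a+b}$, let $q_{\mathbf c}$ be the projection in this algebra on which the $i$th clock reads $c_i$ for every $i$.

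\medskip
\noindent\underline{\textbf{Step 1}}: We average over time. Since $\omega$ is invariant, $\omega(z)$ is unchanged when each $x_i$ is replaced by $\alpha_{l_ikT_n}(x_i)$. For $1\le k\le K$, Eq. \eqref{Convergence} gives
\[
\bigl\Vert\alpha_{l_ikT_n}-\alpha^{n+1}_{l_ikT_n}\bigr\Vert\le4\gamma_{n+1}\abs{l_i}KT_n\le8\pi\abs{l_i}r_n^{-1/2}=o(1).
\]
We may therefore use $\alpha^{n+1}$ in place of $\alpha$. Averaging over $k$ and applying Eq. \eqref{Ticks}, we get
\[
\omega(z)=\omega\Bigl(\sum_{\mathbf c}A_{\mathbf c}\Bigl(\frac1K\sum_{k=1}^KA^{-1}_{\mathbf c-k\mathbf l}(z)\Bigr)\otimes q_{\mathbf c}\Bigr)+o(1).
\]
The tuple $\mathbf c$ is constant on the blocks of $\pi(\mathbf c,\mathbf l)$, so $A_{\mathbf c}$ fixes $\cT_{\pi(\mathbf c,\mathbf l)}(z)$. The $q_{\mathbf c}$ are mutually orthogonal. Hence Lemma \ref{Clock} yields
\begin{equation}\label{Averaged}
\omega(z)=\omega(Y_n)+o(1),\qquad Y_n=\sum_{\mathbf c}\cT_{\pi(\mathbf c,\mathbf l)}(z)\otimes q_{\mathbf c},\qquad\norm{Y_n}\le1.
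\end{equation}

\medskip
\noindent\underline{\textbf{Step 2}}: We use the marginals. Call $\mathbf c$ \textit{good} if its left entries are distinct and its right entries are distinct. Put
\[
\mathbf Q=Q^{\otimes a}\otimes(Q^{op})^{\otimes b},\qquad \Pi_n=\sum_{\mathbf c\text{ good}}\mathbf Q\otimes q_{\mathbf c}.
\]
The projection $\Pi_n$ is the product of a projection on the left side and a projection on the right side. The marginals of $\omega$ are $\varphi^{\otimes a}$ and $\varphi^{\otimes b}$. By Eq. \eqref{Convergence}, the restriction of $\varphi$ to $M_{n+1}$ is within $O(2^{-n})$ of the state with density $\rho_\cK\otimes r_n^{-1}1$. In tensor powers of that state, the clocks are independent and uniform, and each copy of $Q$ has measure at least $1-2^{-n}$. Thus $\omega(\Pi_n)\to1$. By Eq. \eqref{Averaged} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Cut}
\omega(z)=\sum_{\mathbf c\text{ good}}\omega\bigl(\mathbf Q\,\cT_{\pi(\mathbf c,\mathbf l)}(z)\,\mathbf Q\otimes q_{\mathbf c}\bigr)+o(1).
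\end{equation}

\medskip
\noindent\underline{\textbf{Step 3}}: We construct the measure. Let $\mathbf c$ be good. Each block of $\pi(\mathbf c,\mathbf l)$ is then a singleton, or a pair consisting of a left index and a right index of the same speed. So $\cT_{\pi(\mathbf c,\mathbf l)}(z)$ is a tensor product of operators $\cT_2(x_i\otimes x_j^{op})$, one for each pair, and operators $\cT_1(x_i)$, one for each singleton. Here and below, a right singleton is understood to lie in the opposite algebra. By Lemma \ref{Bath}, $\mathbf Q\,\cT_{\pi(\mathbf c,\mathbf l)}(z)\,\mathbf Q$ is within $(a+b)2^{-n}$ in norm of
\begin{equation}\label{Prepared}
\bigotimes_{\text{pairs }\{i,j\}}\Psi(f_{x_i,x_j})\ \otimes\bigotimes_{\text{singletons }\{i\}}\varphi_n(x_i)\,Q.
\end{equation}
By orthogonality of the $q_{\mathbf c}$, making this replacement in all terms of Eq. \eqref{Cut} costs at most $(a+b)2^{-n}$ in total.

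Suppose there are $d$ pairs, and let $X=(G/T_n\Z)\sqcup\{\infty\}$. Since $\Psi$ is completely positive,
\[
f\mapsto\omega\Bigl(\Psi^{\otimes d}(f)\otimes\bigotimes_{\text{singletons}}Q\otimes q_{\mathbf c}\Bigr)
\]
is a positive functional on $C(X^d)$. It is a measure of mass $\omega(\mathbf Q\otimes q_{\mathbf c})$ that does not depend on $z$.

Represent $G/T_n\Z$ by $G\cap(-T_n/2,T_n/2]$. A point of $X^d$ then determines an element of $\cS$, by placing its coordinates at the entries given by the pairs and $\infty$ elsewhere. Push the measure forward to $\cS$, and sum over the good $\mathbf c$. We obtain a positive measure $\mu_n$ on $\cS$, of mass $\omega(\Pi_n)$ and independent of $z$. It is carried by the matrices whose finite entries have modulus at most $T_n/2$. By Eq. \eqref{Cut} and \eqref{Prepared},
\[
\omega(z)=\int_\cS\omega^n_s(z)\,d\mu_n(s)+o(1),
\]
where $\omega_s^n$ is given by Eq. \eqref{OffDiagonal} for the $n$th finite system. By Proposition \ref{Mixing} and Eq. \eqref{Convergence}, we may replace $\omega^n_s$ by $\omega_s$ here.

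Let $\mu$ be a weak$^*$ limit point of $(\mu_n)$. It is a probability measure, and $s\mapsto\omega_s(z)$ is continuous on the compact space $\cS$. Hence $\omega(z)=\int_\cS\omega_s(z)\,d\mu(s)$ for every $z$ as above. The Markov maps of these two joinings are contractions for the GNS norms, and their matrix coefficients agree on dense subspaces. So the two joinings are equal.
\end{proof}

\section{Consequences}

Throughout this section $\fM$ is any of the three systems of \S4. We will use the following observation.

\begin{lemma}\label{Convex}
Let $\Phi=\int_\cS\Phi_s\,d\mu(s)$, and suppose that $\Phi(x)$ and $x$ have the same GNS norm. Then $\Phi_s(x)=\Phi(x)$ for every $s$ in the support of $\mu$. In particular, every embedding of $\fM^{l_1,\dots,l_a}$ into $\fM^{l_{a+1},\dots,l_{a+b}}$ is one of the maps $\Phi_s$, with every left index matched.
\end{lemma}

\begin{proof}
The vectors $\Phi_s(x)\Omega$ lie in a closed ball of a Hilbert space, depend weakly continuously on $s$, and have their barycenter on the boundary of the ball. So they all equal that barycenter, for $s$ in the support. An embedding preserves the GNS norm of every $x$, and $\Phi_s$ is injective only if every left index is matched.
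\end{proof}

For a finite set $I$, the group $G^I\rtimes\operatorname{Sym}(I)$ acts on $M^{\otimes I}$ by time shifts and permutations of the factors. The next result is the analogue of Rudolph's description of the subsystems of Cartesian powers.

\begin{theorem}\label{Subsystems}
The subsystems of $\fM^{1,\dots,1}$, on $M^{\otimes a}$, are exactly the fixed point algebras $(M^{\otimes I})^F$, where $I\subseteq\{1,\dots,a\}$ and $F$ is a finite subgroup of $G^I\rtimes\operatorname{Sym}(I)$.
\end{theorem}

\begin{proof}
These algebras are clearly subsystems. Conversely, let $N$ be a subsystem, and write the conditional expectation onto it as $\int\Phi_s\,d\mu(s)$. View an element of $\cS$ as a partial bijection of $\{1,\dots,a\}$ labelled by times. Composition makes $\cS$ a semigroup, with $\Phi_s\Phi_{s'}=\Phi_{ss'}$.

Let $\Sigma$ be the closed subsemigroup of those $s$ for which $\Phi_s$ fixes $N$ pointwise. By Lemma \ref{Convex} it contains the support of $\mu$. So $N$ is the set of common fixed points of the $\Phi_s$ with $s\in\Sigma$.

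Choose $s\in\Sigma$ whose range $I$ has the least possible size. Then $N\subseteq M^{\otimes I}$. Minimality applied to $s^2$ shows that the domain of $s$ is $I$. Minimality applied to $ss's$ shows that every $s'\in\Sigma$ maps $I$ onto $I$. The restrictions to $I$ of the elements of $\Sigma$ therefore form a compact subsemigroup $F$ of $G^I\rtimes\operatorname{Sym}(I)$, and $N=(M^{\otimes I})^F$. A compact subsemigroup of a topological group is a subgroup. It is finite here because $G^I$ has no nontrivial compact subgroup.
\end{proof}

Taking $a=b=1$ in the last two results and in Theorem \ref{Main} gives the following. For the density statement we use \S\ref{Facts}(3).

\begin{corollary}\label{Prime}
\begin{enumerate}
\item There is a mixing automorphism $\theta$ of $R$ whose only invariant von Neumann subalgebras are $\C1$ and $R$. It commutes only with its powers, so it has no roots. Its nonzero powers are pairwise disjoint.
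\item There is a norm dense set of faithful normal states $\varphi$ on $R_\infty$ with the following properties. The only von Neumann subalgebras that admit a $\varphi$--preserving conditional expectation are $\C1$ and $R_\infty$. Equivalently, $\{\sigma^\varphi_t(x):t\in\R\}$ generates $R_\infty$ as a von Neumann algebra for every nonscalar $x$. The only $\varphi$--preserving automorphisms are the $\sigma_t^\varphi$.
\end{enumerate}
\end{corollary}

The next examples follow those in \cite{Ru}.

\begin{corollary}\label{Machine}
In each of the three settings of Theorem \ref{Main}, there are
\begin{enumerate}
\item two mixing systems that are not disjoint and have no nontrivial common subsystem;
\item two nonisomorphic mixing systems, each of which embeds in the other.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $N\subset M\otimes M$ be the fixed point algebra of the flip. A unitary implementing the flip would be a nonscalar eigenoperator of the mixing action $\alpha\otimes\alpha$. So the flip is outer and $N$ is a factor. All the algebras below are thus injective factors of the same type as $M$.

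(1) The map $x\mapsto\frac12(x\otimes1+1\otimes x)$ is a nontrivial joining from $M$ to $N$. Since $\fM$ is prime, a nontrivial common subsystem would give an embedding of $M$ into $N$. By Lemma \ref{Convex} its range would be $M\otimes1$ or $1\otimes M$, and neither is contained in $N$.

(2) The systems on $M^{\otimes\mathbb N}$ and $N\otimes M^{\otimes\mathbb N}$ embed in each other. Regard the second as a subsystem of $M^{\otimes\mathbb N}$, with $N$ in the first two places.

Let $\iota:M\to M^{\otimes\mathbb N}$ be any embedding, and let $x\ne0$ satisfy $\varphi(x)=0$. Write $x_j$ for the expectation of $\iota(x)$ onto the $j$th copy of $M$. Apply Theorem \ref{Main} to $\iota$ followed by the expectation onto the first $b$ copies, and let $b\to\infty$. This gives $\iota(x)=\sum_jx_j$ in the GNS space, with
\[
\sum_j\norm{x_j}_\varphi\le\norm{x}_\varphi,\qquad\sum_j\norm{x_j}^2_\varphi=\norm{x}^2_\varphi.
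\]
So exactly one $x_j$ is nonzero, and by linearity $j$ does not depend on $x$. As $\fM$ is prime, $\iota(M)$ is the whole $j$th copy.

If $\iota(M)$ lies in $N\otimes M^{\otimes\mathbb N}$, then $j\ge3$. Hence every embedding of $M^{\otimes\mathbb N}$ into $N\otimes M^{\otimes\mathbb N}$ has range inside $1\otimes M^{\otimes\mathbb N}$, and is not onto.
\end{proof}

Commutative dynamics leaves no trace in our tracial examples.

\begin{corollary}\label{Classical}
If $\beta=0$, then $\fM$ is disjoint from every system on an abelian von Neumann algebra.
\end{corollary}

\begin{proof}
Let $\Phi$ be a joining from $\fM$ to such a system, and write
\[
\Phi^*\Phi=\int_G\alpha_t\,d\mu(t)+\mu(\{\infty\})\,\varphi(\cdot)1.
\]
Choose $r_n^2$ unitaries $v$ that form an orthonormal basis of the algebra of the $n$th clock, for instance the Weyl operators. Every state $\chi$ on this algebra satisfies $\sum_v\abs{\chi(v)}^2\le r_n$. As $\Phi$ has abelian range, it follows that $\sum_v\norm{\Phi(v)}_2^2\le r_n$.

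The action $\alpha^n$ fixes each $v$, so $\norm{\alpha_t(v)-v}\le4\gamma_n\abs{t}$. Therefore
\[
\frac1{r_n}\ge\frac1{r_n^2}\sum_v\varphi\bigl(v^*\Phi^*\Phi(v)\bigr)\ge\int_G\max(1-4\gamma_n\abs{t},-1)\,d\mu(t).
\]
Letting $n\to\infty$ gives $\mu(G)=0$. So $\Phi^*\Phi$ is the trivial joining, and hence so is $\Phi$.
\end{proof}

We end with a generic analogue of King's weak closure theorem \cite{Ki1}. Identify a self--joining $\Phi$ with the contraction $x\Omega_\varphi\mapsto\Phi(x)\Omega_\varphi$. Let $u_t$ denote the unitary obtained in this way from $\alpha_t$. A system has the \textbf{weak closure property} if all its self--joinings lie in the weakly closed convex hull of $\{u_t:t\in G\}$. Automorphism groups carry the $u$--topology, and states carry the norm topology.

\begin{theorem}\label{Generic}
\begin{enumerate}
\item The automorphisms $\theta$ of $R$ with the weak closure property form a dense $G_\delta$ subset of $\Aut(R)$. For each of them, the centralizer of $\theta$ is the closure of $\{\theta^n:n\in\Z\}$.
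\item The states $\varphi$ whose modular flow has the weak closure property form a dense $G_\delta$ subset of the faithful normal states on $R_\infty$. For each of them, $\Aut(R_\infty,\varphi)$ is the closure of $\{\sigma_t^\varphi:t\in\R\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a standard form, and a metric $d$ for the weak operator topology on the ball of contractions. Let $p$ denote the parameter, which is $\theta$ in (1) and $\varphi$ in (2). The vacuum vector and the unitaries $u_t^p$ depend strongly continuously on $p$, by \S\ref{Facts}(1) in the second case.

Suppose that $p_k\to p$ and that $\Phi_k$ is a self--joining for $p_k$. Any pointwise weak$^*$ cluster point of $(\Phi_k)$ is then a self--joining for $p$, and its contraction is the corresponding weak limit. It follows that for each $\varepsilon>0$ the set
\[
\bigl\{p:\ d\bigl(\Phi,\operatorname{conv}\{u^p_t:t\in G\}\bigr)<\varepsilon\text{ for every self--joining }\Phi\text{ for }p\bigr\}
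\]
is open. So the weak closure property defines a $G_\delta$ set. It contains the systems of \S4, by Theorem \ref{Main} and because mixing makes the trivial joining a weak limit of the $u_t$.

Density in (2) follows from \S\ref{Facts}(3). For (1), recall that every automorphism of $R$ is approximately inner. So on a given finite set it is close in $2$--norm to $\Ad u$, where $u$ is a unitary of finite order in a matrix subfactor $M_0$ that almost contains the set. Start the construction of \S4 from $M_0$, with $U_1^0=u$ and with $T_0$ a large multiple of the order of $u$. Identify $M$ with $R$ by an isomorphism that fixes $M_0$. By Eq. \eqref{Convergence}, the resulting automorphism is within $8\pi/T_0$ of $\Ad u$ on $M_0$.

Finally, a state--preserving automorphism commuting with the action is a self--joining whose contraction is unitary, and hence an extreme point of the ball. By Milman's theorem it lies in the weak closure of $\{u_t\}$. On unitaries the weak and strong topologies agree, and they induce the $u$--topology on automorphisms.
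\end{proof}

Our construction relies on approximation by matrix algebras. We do not know whether every factor of type $\mathrm{III}_1$ has a state with minimal self--joinings.

\end{document}
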